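# The Communication and Streaming Complexity of Matrix Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang recently proved that one non-adaptive linear sketch needs nearly $n^2$ measurements to approximate the trace norm of an $n\times n$ matrix within a constant factor. We go beyond linearity, non-adaptivity, constant factors and Schatten norms.

- Approximating the trace norm within a factor $D$ needs $\widetilde\Theta(n^2/D^4)$ bits of arbitrary one-way communication, for every $1\le D\le\sqrt n$.
- With $R$ passes, a turnstile algorithm still needs $n^2/\mathrm{poly}(D,R,\log n)$ bits.
- For every unitarily invariant norm, an explicit formula gives the one-pass trade-off between space and approximation, up to polylogarithmic factors. One Gaussian sketch attains it for all norms.

## 1. Introduction

Write $\|X\|_p$ for the $\ell_p$ norm of the singular values of a real $n\times n$ matrix $X$. The case $p=1$ is the trace norm. A *$D$-approximation* outputs a number in $[\|X\|,D\|X\|]$ with probability at least $2/3$ on every input. We use three models, all with free public randomness.

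- **Protocols.** Alice and Bob hold integer matrices $A,B$ with entries bounded by $n^C$, and $X=A+B$. They exchange $R$ messages, and then one of them answers.
- **Sketches.** The algorithm makes $R$ batches of real linear measurements of $X$. Each batch may depend on earlier answers.
- **Turnstile streams.** The algorithm makes $R$ passes over at most $n^C$ updates $X_{ij}\leftarrow X_{ij}\pm1$. We count the bits stored between updates.

Here $C$ is a sufficiently large constant.

### Previous results

For constant $D$ and $p$ not an even integer, Yang [Y] proved a lower bound of $n^2/(\log n)^{A_{p,D}}$ for one-round sketches. Using Jiang, Liu and Yu [JLY], he transferred it to one-pass streams. Tight one-round bounds for even $p$ and the operator norm are due to Li and Woodruff [LW2]. To my knowledge, the rest of the picture was as follows.

- **Large $D$.** Li and Woodruff [LW3] approximate the trace norm in $\widetilde O(n^2/D^4)$ bits. They proved optimality only among bilinear embeddings.
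- **Communication.** The known bounds for the trace norm were at most linear in $n$. They are $n^{1-g(\varepsilon)}$ for $D=1+\varepsilon$ [LW1], and $\Omega(\sqrt n/(D\log n))$ for nonlinear sketches [AKR].
- **Several passes.** No superlinear bound was known for constant $D$, even with two passes; see [AKSY] for nearly linear bounds. For the different problem of low-rank recovery, [KW] handles $o(\log n/\log\log n)$ rounds of measurements.
- **General norms.** Symmetric *vector* norms were characterized in [BBCKY], which asked for extensions to other norms. No analogue was known for matrix norms.

### New results

Constants $C,c>0$ depend only on $p$, and $n$ is sufficiently large.

**Theorem 1 (communication).** For $0<p<2$, every $R$-message protocol that $D$-approximates $\|X\|_p$ uses at least
$$\frac{n^2}{D^{4p/(2-p)}\,(\log n)^{CR}}$$
bits. For non-even $p>2$, the same holds with $D^C$ in the denominator.

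Thus the bound $n^2/D^4$ of [LW3] is optimal for all one-way protocols and one-pass algorithms. It remains optimal up to $n^{o(1)}$ for $o(\log n/\log\log n)$ messages or passes.

**Theorem 2 (many passes).** Let $p>0$ not be an even integer. To $D$-approximate $\|X\|_p$, every $R$-round sketch needs at least $n^2/(DR\log n)^C$ measurements. Every $R$-pass turnstile algorithm needs that many bits.

In particular, $n^{o(1)}$ passes and an $n^{o(1)}$ approximation factor still require $n^{2-o(1)}$ space.

Every unitarily invariant norm is a symmetric norm $E$ on $\mathbb R^n$ applied to the singular values. For $1\le r\le n$, define
$$\Delta_E(r)=\sup\left\{\frac{\|x\|_E}{\|y\|_E}:\ \|y\|_\infty\le1,\ \ \|y\|_2^2\ge r,\ \ \|x\|_{2q}\le\max(1,\|y\|_{2q})\text{ for }q=1,2,\dots\right\}.$$

**Theorem 3 (all norms).** There is an absolute constant $C$ such that, for every $E$ and $r$:

(a) A one-round sketch with $r^2\log^Cn$ measurements gives a $\Delta_E(r)\log^Cn$-approximation. Its measurements do not depend on $E$.

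(b) Every one-round sketch with $1\le D\le\Delta_E(r)/\log^Cn$ needs $r^2/\log^Cn$ measurements.

Both statements also hold for the number of bits of one-pass turnstile algorithms.

For example, the trace norm has $\Delta_E(r)\asymp\sqrt{n/r}$. The streaming lower bounds use a general simulation theorem.

**Theorem 4 (passes become rounds).** Consider an $R$-pass, $s$-bit turnstile algorithm on $\mathbb Z^N$, and let $H\ge1$. There are $\sigma=\mathrm{poly}(N,H,R,s)$ and a sketch with $2R-1$ rounds of $O(Rs)$ measurements each, with the following property.

For every $x\in\mathbb R^N$ with $\|x\|_2\le H$, the sketch's output is within total variation $0.01$ of the algorithm's output on a certain random stream. This stream sums to $\lfloor\sigma(x+Z)\rfloor$, with $Z$ standard Gaussian. Its length is $\mathrm{poly}(N,H,R,s)$ with probability $0.99$.

Earlier simulations of this kind need extremely long streams [LNW, AHLW], modular updates [HLY], or a single pass [JLY].

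I do not determine the logarithmic factors, or the best exponents of $D$ and $R$ in Theorem 2.

### Method

Like [Y], we compare spectra with equal low moments. The new device is a *catalyst*: a block of small norm that is reused in many steps. Each step changes the spectrum slightly and undetectably, and together the steps produce an arbitrarily large gap. The catalyst is the root set of a Chebyshev polynomial in Section 3, and a Gaussian matrix in Section 5.

## 2. Preliminaries

Put $H_n=\sum_{j\le n}1/j$, and let $T_j$ denote the Chebyshev polynomials. We use Gaussian concentration, the Gaussian Poincaré inequality, and the following standard facts.

- **(F1)** A Hilbert-space-valued Gaussian polynomial of degree $d$ satisfies $\|f\|_q\le(q-1)^{d/2}\|f\|_2$ for $q\ge2$. An $a\times b$ Gaussian matrix has operator norm at most $\sqrt a+\sqrt b+t$, except with probability $e^{-t^2/2}$.
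- **(F2)** If $F$ is 1-Lipschitz on $SU(r)$ in Frobenius norm, then $\Pr[F\ge\mathbb EF+t]\le e^{-crt^2}$ for $r\ge3$ [Me].
- **(F3)** If $z$ is uniform in $\{\pm1\}^N$, $P$ is an orthogonal projection of rank $d$, and $b$ is fixed, then $\Pr[\|P(z-b)\|^2<d/4]\le2e^{-cd}$ [RV].
- **(F4)** For an $r\times r$ Gaussian matrix $G$, the expected spectral distribution of $G^TG/r$ is within Kolmogorov distance $O(r^{-c})$ of the Marchenko–Pastur law [Bai].

A lower bound below 1 is trivial, so we assume throughout that the claimed bound exceeds 1. Our hard instances are real, and all their scales are polynomial in $n$. After multiplying them by a large power of $n$, rounding entries or adding a standard Gaussian matrix does not affect the norm gap.

**Rounding a sketch.** A one-round sketch with $k$ measurements gives a one-message protocol, and a one-pass algorithm, with $O(k\log n)$ bits. Make its rows orthonormal, round its coefficients to polynomially fine precision, and add $N(0,\eta^2I_k)$ to the result, where $\eta$ is a small inverse polynomial. The outcome is within total variation $o(1)$ of the exact sketch of $X+\eta Z$. Tiny estimates are replaced by zero.

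**Lemma 2.1.** Let $a\ge0$ and $m\ge1$ be integers, and let $u_\pm>0$ satisfy $au_-<1<u_+$. Call $iu_-$ $(0\le i\le a)$ the *lower nodes* and $j^2u_+$ $(1\le j\le m)$ the *upper nodes*. There are weights $\lambda_u$ on these nodes such that
$$\psi=\delta_1-\sum_u\lambda_u\delta_u$$
annihilates all polynomials of degree at most $m$. They satisfy $|\lambda_u|\le u_-^{-a}$ at lower nodes and $|\lambda_u|\le2u_+^{-(a+1)}$ at upper nodes.

*Proof.* Take the Lagrange weights $\lambda_u=\prod_{v\ne u}(1-v)/(u-v)$. If $u$ is a lower node, the lower factors contribute at most $u_-^{-a}$, and each upper factor is at most 1. If $u=j^2u_+$, each lower factor is at most $1/u_+$, and the upper factors contribute at most
$$\prod_{i\le m,\ i\ne j}\frac{i^2}{|i^2-j^2|}=\frac{2\,m!^2}{(m-j)!\,(m+j)!}\le2.\qquad\square\tag{1}$$

For non-even $p$, take $a=\lfloor p/2\rfloor$ and $u_+=1/u_-=B>a+1$. With $\gamma=\mathrm{dist}(p/2,\mathbb Z)>0$, we get
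$$\sum_u|\lambda_u|u^{p/2}\le Cm^{p+1}B^{-\gamma},\qquad\sum_u|\lambda_u|\le CmB^a.\tag{2}$$

## 3. Communication: proof of Theorem 1

In this section $r$ is even, $r_0\le r\le n$, and $\ell=\lceil C\log n\rceil$, where $r_0$ and $C$ are large absolute constants.

### 3.1 Interleaved products

Interleaved products were studied over finite groups in [GV, Sh], and for four unitary matrices in [AGL]. We use the same character method, but must tolerate messages of $r^2$ bits.

**Lemma 3.1.** Let $L\ge\ell$, and let $a_1,\dots,a_L,b_1,\dots,b_{L-1}$ be independent Haar elements of $SU(r)$. Let $M$ be an $r^2$-bit function of $a$, and put $y=a_1b_1\cdots b_{L-1}a_L$. Then $(M,b,y)$ is within total variation $n^{-10}$ of $(M,b,y')$, where $y'$ is an independent Haar element.

*Proof.* Put $h=r/2$. Index the irreducible representations $\rho_\lambda$ by integers $\lambda_1\ge\dots\ge\lambda_r$ with $\lambda_{h+1}=0$. Let $d_\lambda$ be the dimension, let $\phi_\lambda=\operatorname{tr}\rho_\lambda/d_\lambda$, and put
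$$w(\lambda)=r\sum_i\log(1+|\lambda_i|/r)\ \ge\ \sum_i\log(1+|\lambda_i|).$$
Weyl's formula is $d_\lambda=\prod_{i<j}\bigl(1+\frac{\lambda_i-\lambda_j}{j-i}\bigr)$. Using $1+x/t\le(1+x/r)^{r/t}$ for $t\le r$ gives the first bound below. Keeping only the factors with $j=i+1$ gives the second:
$$d_\lambda\le e^{2H_rw(\lambda)},\qquad\sum_\lambda d_\lambda^{-2}\le2^r.\tag{3}$$

Let $a'$ be a conditionally independent copy of $a$ given $M$. Schur's lemma gives $\mathbb E_b\rho_\lambda(bgb^{-1})=\phi_\lambda(g)I$. By Plancherel, the expected $\chi^2$-divergence of the law of $y$ given $(M,b)$ from Haar measure is therefore
$$\sum_{\lambda\ne0}d_\lambda^2\ \mathbb E\prod_{i=1}^L\phi_\lambda(a_ia_i'^{-1}).\tag{4}$$

The matrix coefficient of a unit highest-weight vector is
$$\omega_\lambda(g)=\prod_{j<r}(\det g_{[j]})^{\lambda_j-\lambda_{j+1}},$$
where $g_{[j]}$ is the leading $j\times j$ block. We have $\phi_\lambda(g)=\mathbb E_u\omega_\lambda(ugu^{-1})$ for Haar $u$. Define $\Omega_\lambda(g)=\mathbb E_k|\omega_\lambda(kgk^{-1})|\le1$, with $k$ Haar in $U(h)\times U(h)$.

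Let $g_i$ be independent Haar conjugates of the elements $a_ia_i'^{-1}$. Then (4) is at most $\sum_{\lambda\neq0}d_\lambda^2\,\mathbb E\prod_i\Omega_\lambda(g_i)$. The tuple $(g_i)$ has density at most $2^{r^2}$, since a message of probability $\mu$ gives conditional density at most $1/\mu$.

Call $g$ *good* if its leading $h\times h$ block $T$ satisfies $\|T\|_F^2\le3h/4$. The other diagonal block $T'$ has the same Frobenius norm. The Haar mean of $\|T\|_F^2$ is $h/2$, so by (F2) a Haar element is bad with probability at most $e^{-cr^2}$. We claim that
$$\Omega_\lambda(g)\le e^{-cw(\lambda)}\quad\text{for good }g.\tag{5}$$

Complementary principal minors of a unitary matrix have equal modulus. Hadamard's inequality therefore gives
$$|\omega_\lambda(g)|\le\prod_{i\le h}\|Te_i\|^{\lambda_i}\prod_{i>h}\|T'e_i\|^{|\lambda_i|}.$$
Conjugation by $k$ replaces the two coordinate bases by independent Haar bases.

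At least $h/8$ eigenvalues of $I-T^*T$ are at least $1/8$. If $Q$ projects onto their eigenvectors, then $\|Tu\|\le e^{-\|Qu\|^2/16}$ for unit $u$. Put $h_0=\lfloor h/16\rfloor$, and expose the basis vectors $u_1,\dots,u_{h_0}$ in order. At each step, the remaining space has dimension $h'\le h$ and meets the range of $Q$ in dimension at least $h_0$. So $\|Qu_i\|^2$ conditionally dominates a variable $\beta\sim\mathrm{Beta}(h_0,h'-h_0)$.

Multiplying $\beta$ by an independent $\mathrm{Gamma}(h')$ variable gives a $\mathrm{Gamma}(h_0)$ variable. Jensen's inequality then yields $\mathbb Ee^{-t\beta}\le(1+t/h)^{-h_0}$. Since the $\lambda_i$ decrease,
$$\mathbb E\prod_{i\le h}\|Tu_i\|^{\lambda_i}\le\prod_{i\le h_0}\Bigl(1+\frac{\lambda_i}{16h}\Bigr)^{-h_0}\le\exp\Bigl(-cr\sum_{i\le h}\log(1+\lambda_i/r)\Bigr).$$
The same argument applies to $T'$, which proves (5).

By (3) and (5), the event that at least half of the $g_i$ are good contributes at most
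$$\sum_{\lambda\ne0}\prod_i(1+|\lambda_i|)^{-50\log n}\le n^{-21}.$$
For the complementary event, use the density bound, Cauchy–Schwarz and $\int\Omega_\lambda^2\le1/d_\lambda$. Its contribution is at most
$$2^{r^2}\bigl(2^Le^{-cLr^2}\bigr)^{1/2}\sum_\lambda d_\lambda^{2-L/2}\le n^{-21}.$$
Total variation is at most the square root of the $\chi^2$-divergence. $\square$

In the *cycle problem* of length $m$, Alice holds $a_1,\dots,a_m\in SU(r)$ and Bob holds $b_1,\dots,b_m\in SU(r)$. These are uniform subject to $a_1b_1\cdots a_mb_m=\pm I$, and the task is to find the sign.

**Lemma 3.2.** Suppose $\ell^R\le m\le n$. For any protocol with $R$ messages of $r^2$ bits each, the acceptance probabilities under the two signs differ by at most $2Rn^{-9}$.

*Proof.* For $R=0$, each player's input is independent of the sign. For $R\ge1$, fix the coins. By cyclic symmetry, assume that Alice sends the first message $M$.

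Split the pairs $(a_i,b_i)$ into $t=\ell^{R-1}$ consecutive groups of at least $\ell$ pairs. Write the product over group $j$ as $y_jb_j'$, where $b_j'$ is its last factor. Let $b^\circ$ collect Bob's other matrices.

Apply Lemma 3.1 to one group at a time, conditioning on the parts of $(a,b^\circ)$ in the other groups. Up to total variation $tn^{-10}$, the tuple $y$ is Haar and independent of $(M,b^\circ)$. Given $(a,b^\circ)$, the tuple $b'$ is uniform subject to $\prod_jy_jb_j'=\pm I$.

Players with an instance $(y,b')$ of length $t$ can therefore sample $(M,b^\circ)$ publicly. Alice samples $a$ given $(M,b^\circ,y)$, and they run the remaining $R-1$ messages. Induction finishes the proof. $\square$

### 3.2 From cycles to spectra

The next lemma belongs to the inverse theory of periodic Jacobi matrices [vM]. We include a proof.

**Lemma 3.3.** Let $p_+,p_-$ be monic real-rooted polynomials of degree $M\ge4$ that differ by a nonzero constant. They are the characteristic polynomials of real symmetric matrices $J_\pm$ supported on the diagonal and on the edges of an $M$-cycle. The two matrices differ only in the sign of one edge.

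*Proof.* Put $q=p_+'/M=p_-'/M$. Its roots $\mu_1,\dots,\mu_{M-1}$ are real. They are simple, because a multiple critical point of a real-rooted polynomial is a root, and $p_+,p_-$ have no common root.

Laguerre's inequality $p'^2\ge pp''$ lets us define real numbers $w_{\pm,j}$ by $w_{\pm,j}^2=-p_\pm(\mu_j)/q'(\mu_j)$. For a common $\beta$,
$$\frac{p_\pm(t)}{q(t)}=t-\beta-\sum_j\frac{w_{\pm,j}^2}{t-\mu_j}.$$
Thus $p_\pm$ is the characteristic polynomial of $\begin{pmatrix}\beta&w_\pm^T\\w_\pm&\Lambda\end{pmatrix}$, where $\Lambda=\mathrm{diag}(\mu_j)$.

Write $w_\pm=f\pm g$. Then $f_jg_j$ is a fixed nonzero multiple of $1/q'(\mu_j)$. Hence $f$ is cyclic for $\Lambda$, and Lagrange interpolation gives $\langle g,\Lambda^if\rangle=0$ for $i\le M-3$. Orthonormalize $f,\Lambda f,\dots,\Lambda^{M-2}f$. In this basis $\Lambda$ is tridiagonal, $f$ is a multiple of the first vector, and $g$ is a multiple of the last. $\square$

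**Proposition 3.4.** Let $m=\ell^R$. Suppose that $u_1,\dots,u_T\in(0,U]$ and $c_1,\dots,c_T\in\mathbb R$ satisfy
$$\sum_ic_iu_i^q=0\quad(1\le q\le m),\qquad4r\Bigl(m+1+\sum_i|c_i|\Bigr)\le n.$$
There are two input distributions that no protocol with $R$ messages of $r^2$ bits distinguishes with advantage $1/n$. Under them, $A+B$ has the singular values of fixed matrices $\Sigma^+$ and $\Sigma^-$. The nonzero singular values of $\Sigma^\pm$, each repeated $4r$ times, are:

- $\lfloor|c_i|\rfloor$ copies of $\sqrt{u_i}$, for each $i$ with $\pm c_i>0$;
- $m$ further values, each at most $m\sqrt{8TU}$.

*Proof.* Rescale so that $U=1/(8Tm^2)$. Fix a protocol on real inputs. Let $P(\Sigma)$ be its acceptance probability on $(W,\,O_1\Sigma O_2-W)$, where $O_1,O_2$ are Haar orthogonal and $W$ has independent $N(0,n^{10})$ entries. This probability depends only on the singular values of $\Sigma$.

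Players holding $A,B$ with $\|A\|_F\le\sqrt n$ can run the protocol on $(O_1AO_2+W,\ O_1BO_2-W)$. They then accept with probability $P(A+B)\pm n^{-4}$.

*One swap.* Take $J_\pm$ from Lemma 3.3, with $M=2m+2$ and spectra in $[-1,1]$. Given a cycle instance of length $m+1$, form a Hermitian block matrix from $J_+$. Multiply its diagonal entries by $I_r$, and its successive edge weights by $a_1,b_1,a_2,\dots$. Each block is known to one player.

Conjugation by the block-diagonal matrix of prefix products turns this matrix into $J_\pm\otimes I_r$, according to the sign of the instance. Regard it as a real matrix, which doubles multiplicities. Alice may append any fixed diagonal block with entries in $[0,1]$. By Lemma 3.2, exchanging the two spectra changes $P$ by at most $3n^{-4}$.

*The catalyst.* On polynomials of degree at most $m$, with the supremum norm on $[0,1]$, define $\mathsf Sf(u)=(f(u)-f(0))/u$. Then $\mathsf S^{m+1}=0$, and Markov's polynomial inequality gives $\|\mathsf S\|\le2m^2$.

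Let $f_0(u)=T_m(2u-1)$. By sign alternation, every $f$ with $\|f-f_0\|<1$ has $m$ roots in $(0,1)$. If both $f$ and $\tilde f=(I-v\mathsf S)f$ are this close to $f_0$, with $0<v\le U$, then
$$(t^2-v)f(t^2)\qquad\text{and}\qquad t^2\tilde f(t^2)$$
are real-rooted and differ by the nonzero constant $vf(0)$.

So one swap *absorbs* $v$. It deletes the squared singular value $v$ and replaces the roots of $f$ by those of $\tilde f$, all with multiplicity $4r$. The reverse swap *emits* $v$.

*The schedule.* Start with the roots of $f_0$ and with $\lfloor c_i\rfloor$ copies of each $u_i$ having $c_i>0$. Let $\tau$ increase from 0 to 1. Whenever $\tau|c_i|$ reaches a positive integer, absorb $u_i$ if $c_i>0$, and emit it if $c_i<0$. The signed numbers $n_i$ of completed operations always satisfy $|n_i-\tau c_i|\le1$.

The operators $\Lambda_i=\log(I-u_i\mathsf S)$ commute and have norm at most $4m^2U$. The moment conditions give $\sum_ic_i\Lambda_i=0$. The current polynomial is therefore
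$$f=\exp\Bigl(\sum_i(n_i-\tau c_i)\Lambda_i\Bigr)f_0,\qquad\text{so}\qquad\|f-f_0\|\le e^{1/2}-1<1.$$
Every swap is thus legal. There are at most $n$ swaps, and they lead from $\Sigma^+$ to $\Sigma^-$. $\square$

Apply the proposition to $N\psi$, where $\psi$ comes from Lemma 2.1 with $a=0$ and $u_+=N$, and the node 0 is discarded. The upper weights have modulus at most 2, which gives the following.

**Corollary 3.5.** Let $N\ge2$ be an integer with $4r(N+3m+1)\le n$. There is an indistinguishable pair as above in which $\Sigma^+$ has at least $4rN$ singular values equal to 1, while $\Sigma^-$ has rank at most $12rm$ and operator norm at most $4m^3\sqrt N$.

*Proof of Theorem 1.* For $p<2$, the norm ratio in Corollary 3.5 is at least $N^{1/p-1/2}/m^C$. It exceeds $CD$ for some $N\le D^{2p/(2-p)}m^{O(1)}$. Take $r$ as large as the corollary permits. The protocol then needs more than $r^2$ bits.

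For non-even $p>2$, apply Proposition 3.4 to $B^{a+1}\psi$, with $\psi$ as in (2) and $B$ an integer. This gives $\|\Sigma^-\|_p^p/\|\Sigma^+\|_p^p\le m^CB^{-\gamma}$. Choose $B=(Dm)^{O(1)}$ and $r=n/(Dm)^{O(1)}$. $\square$

## 4. Passes become rounds: proof of Theorem 4

Fix the algorithm's coins. Put $\Lambda=Rs$ and $\delta=1/(600R)$, and choose integers
$$\sigma\asymp HN^{3/2}\Lambda/\delta,\qquad M\asymp\sigma^2H^2N\Lambda/\delta^2,$$
with large implied constants. The stream consists of independent uniform vectors $z_1,\dots,z_{2M}\in\{\pm1\}^N$, followed by $w=\lfloor\sigma(x+Z)\rfloor-\sum_iz_i$. Each vector is written as unit updates.

Split each pass into two *phases*. The first reads $z_1,\dots,z_M$, and the second reads the rest. A transcript $\pi$ of the first $j$ phases lists the memory state after each vector. The inputs producing $\pi$ form a product set $S_1\times\dots\times S_{2M}\times S_*$.

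Let $\mu(\pi)=\prod_i|S_i|/2^N$. The probability of $\pi$ is
$$P_x(\pi)=\mu(\pi)\,\mathbb E\,g_\pi(x-S),\qquad S=\sigma^{-1}\sum_iz_i,\qquad g_\pi(y)=\Pr\bigl[\lfloor\sigma(y+Z)\rfloor\in S_*\bigr].$$
Here and below, the $z_i$ are independent and uniform on the sets $S_i$. Once the at most $R$ states following $w$ are fixed, the $z_i$ determine the transcript. Hence $\sum_\pi\mu(\pi)\le2^\Lambda$.

For either half $I$ of $\{1,\dots,2M\}$, put $\Sigma_I=M^{-1}\sum_{i\in I}\mathrm{Cov}(z_i)$. Let $V_I(\pi)$ be the span of its eigenvectors with eigenvalue below $1/16$.

**Claim A.** Under every $P_x$, we have $\dim V_I(\pi)\le C\Lambda$ with probability at least $1-\delta$.

There are at most $2^{(2M+1)\Lambda}$ transcripts, and $P_x\le\mu$. So $\mu(\pi)\ge2^{-4M\Lambda}$ with probability at least $1-\delta$. In that case, at least half of the sets $S_i$ with $i\in I$ have density at least $2^{-8\Lambda}$.

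Suppose $d=\dim V_I>C\Lambda$. For these indices, (F3) gives $\mathbb E\|P_{V_I}(z_i-\mathbb Ez_i)\|^2\ge d/8$. Thus $\operatorname{tr}(P_{V_I}\Sigma_I)\ge d/16$, contradicting the definition of $V_I$.

**Claim B.** If $u\perp V_I(\pi)$ and $\|u\|\le H$, then
$$|P_{x+u}(\pi)-P_x(\pi)|\le\delta\bigl(P_x(\pi)+2^{-\Lambda}\mu(\pi)\bigr).$$

Put $g=g_\pi+2^{-\Lambda}$ and $\Gamma(x)=\mathbb Eg(x-S)$. Differentiate the Gaussian kernel and truncate the relevant Gaussian coordinate at $C\sqrt\Lambda$. This gives
$$\|\nabla g\|\le C\sqrt\Lambda\,g,\qquad\|\nabla^2g\|_{\rm op}\le C\Lambda\,g.$$
In particular, $g$ changes by at most a constant factor over distances $2\sqrt N/\sigma$.

Choose $\theta$ with $\Sigma_I\theta=u$ and $\|\theta\|\le16H$, and put $y_i=z_i-\mathbb Ez_i$. Expand $g$ and $\nabla g$ around $x-S+y_i/\sigma$, which is independent of $y_i$. We obtain
$$\mathbb E[\langle\theta,y_i\rangle g(x-S)]=-\sigma^{-1}\langle\mathrm{Cov}(z_i)\theta,\nabla\Gamma\rangle+O(HN^{3/2}\Lambda\sigma^{-2})\,\Gamma.$$
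By Hoeffding's inequality, $\zeta=\sum_{i\in I}\langle\theta,y_i\rangle$ is subgaussian with parameter $O(H\sqrt{MN})$. Since $g\le2$ and $\Gamma\ge2^{-\Lambda}$, truncation gives $\mathbb E[|\zeta|g(x-S)]\le CH\sqrt{MN\Lambda}\,\Gamma$. Summing over $i\in I$ yields, for every $x$,
$$|\partial_u\log\Gamma|\le C\sigma H\sqrt{N\Lambda/M}+CHN^{3/2}\Lambda/\sigma\le\delta/2.$$
Integration proves the claim.

**The simulation.** Suppose $\pi$ has been generated, and let $I$ be the half that is *not* read in the next phase. Abort if $\dim V_I(\pi)>C\Lambda$. Otherwise measure $x'=P_{V_I(\pi)}x$, and sample the next transcript $\pi'$ from $P_{x'}(\cdot\mid\pi)$.

The sets $S_i$ with $i\in I$ do not change in this phase, so $V_I(\pi')=V_I(\pi)$. Claim B gives
$$\sum_\pi P_x(\pi)\,d_{\rm TV}\bigl(P_x(\cdot\mid\pi),P_{x'}(\cdot\mid\pi)\bigr)\le\sum_{\pi'}|P_x(\pi')-P_{x'}(\pi')|\le2\delta.$$
Together with Claim A, the total error over the $2R$ phases is at most $6R\delta=0.01$. The first phase needs no measurements, since there $\Sigma_I$ is the identity. $\square$

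## 5. Many rounds: proof of Theorem 2

Let $G$ be an $r\times r$ standard Gaussian matrix, with $r$ large. Norms of functions refer to its law. Call a function *invariant* if it depends only on the singular values.

### 5.1 Hiding one singular value in a Gaussian matrix

Let $Y_x=O_1(x\oplus G_0)O_2^T$, where $G_0$ is an $(r-1)\times(r-1)$ Gaussian matrix and $O_1,O_2$ are Haar orthogonal. With $h_\alpha$ the orthonormal Hermite polynomials, put
$$f_{d,x}=\sum_{|\alpha|=d}\mathbb E[h_\alpha(Y_x)]\,h_\alpha.$$
This function is invariant. As a function of $x$, it is an even polynomial of degree at most $d$. For $0<\rho<1$, the matrix $\rho Y_x+\sqrt{1-\rho^2}Z$ has density $\sum_d\rho^df_{d,x}$ with respect to the law of $G$.

**Lemma 5.1.** If $x^2\le r-2$ and $0<t<1$, then $\sum_dt^d\|f_{d,x}\|_2^2\le2r(1-t^2)^{-3/2}$.

*Proof.* Condition on the first columns $u,v$ of $O_1,O_2$. Then $Y_x$ is a Gaussian matrix conditioned to have projection $xuv^T$ onto $W=\{ub^T+av^T:a,b\in\mathbb R^r\}$.

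Take an independent copy $u',v',W'$. By Mehler's formula, the sum equals $\mathbb E\mathcal K$, where $\mathcal K$ is the product, over pairs of principal vectors of $W$ and $W'$, of
$$(1-t^2\tau^2)^{-1/2}\exp\frac{2t\tau zz'-t^2\tau^2(z^2+z'^2)}{2(1-t^2\tau^2)}.$$
Here $\tau$ is the inner product of the pair, and $z,z'$ are the corresponding coordinates of $xuv^T$ and $xu'v'^T$.

Put $\alpha=\langle u,u'\rangle$, $\beta=\langle v,v'\rangle$ and $b=\alpha\beta$. There are $r-2$ pairs with $\tau=\alpha$ and $r-2$ pairs with $\tau=\beta$. All of them have $z=z'=0$.

Inside the four-dimensional space $\mathrm{span}(u,u')\otimes\mathrm{span}(v,v')$, the spaces $W,W'$ are hyperplanes with normals $u_\perp\otimes v_\perp$ and $u'_\perp\otimes v'_\perp$. They give one pair with $\tau=-b$ and $z=z'=x\sqrt\kappa$, where
$$\kappa=\frac{(1-\alpha^2)(1-\beta^2)}{1-b^2}\le\frac{1-b}{1+b}.$$
They also share a plane. The projections of $uv^T$ and $u'v'^T$ onto it have squared norm $1-\kappa$ and inner product $b(1+\kappa)$. Therefore
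$$\mathcal K\le(1-t^2)^{-3/2}\bigl[(1-t^2\alpha^2)(1-t^2\beta^2)\bigr]^{-(r-2)/2}e^{x^2q},\qquad q=\frac{tb(1+\kappa)-t^2(1-\kappa)}{1-t^2}-\frac{\kappa tb}{1-tb}.$$

The quantity $q$ increases with $\kappa$. With $\eta=\max(\alpha^2,\beta^2)$, we get
$$q\le\frac{t(1-t)b}{(1+t)(1-tb)}\le\frac12\cdot\frac{(1-t^2)\eta}{1-t^2\eta}\le\frac12\log\frac{1-t^2\eta}{1-\eta}.$$
Hence $\mathcal K\le(1-t^2)^{-3/2}[(1-\alpha^2)(1-\beta^2)]^{-(r-2)/2}$. The variables $\alpha,\beta$ are independent, each with density at most $\sqrt{r/2\pi}\,(1-\alpha^2)^{(r-3)/2}$. Integration finishes the proof. $\square$

### 5.2 Invariant polynomials of high degree are invisible

**Lemma 5.2.** There is an absolute constant $C$ such that the following holds whenever $d\ge C$, $r\ge d^C$ and $k\le r^2/d^C$. Let $f$ be invariant and of pure Hermite degree $d$. Apply a deterministic $R$-round sketch with $k$ measurements to $G$, and let $\mathcal F_j$ be generated by the first $j$ rounds. Then
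$$\|\mathbb E[f\mid\mathcal F_R]\|_2^2\le CR\,2^{-d/R}\|f\|_2^2.$$

*Proof.* We may assume that all measurements are orthonormal.

**Step 1: some round must account for degree $d/R$.** Given $\mathcal F_{j-1}$, the unmeasured coordinates are standard Gaussian. Expand $f$ by its Hermite degree $a$ in the coordinates of round $j$ and its Hermite degree $b$ in the remaining ones. Let $w_j(a,b)$ be the expected squared norm of this component, and put $W_j(b)=\sum_aw_j(a,b)$.

Then $W_{j-1}(e)=\sum_{a+b=e}w_j(a,b)$, where $W_0$ is supported at $d$. With $s=d/R$,
$$\sum_{b\le d-js}W_j(b)\le\sum_{e<d-(j-1)s}W_{j-1}(e)+2^{-s}\sum_{a,b}2^aw_j(a,b).$$
Let $\xi_j=\sum_i\zeta_iA_i$, where the $A_i$ are the measurement matrices of round $j$ and the $\zeta_i$ are fresh standard complex Gaussians. The identity $\mathrm{He}_a(g+\zeta)=\sum_l\binom al\mathrm{He}_{a-l}(g)\zeta^l$ shows that $\sum_{a,b}2^aw_j(a,b)=\mathbb E|f(G+\xi_j)|^2$. Hence
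$$\|\mathbb E[f\mid\mathcal F_R]\|_2^2=W_R(0)\le2^{-d/R}\sum_j\mathbb E|f(G+\xi_j)|^2.$$

Fix a round. Write $\xi$ for its Gaussian and $P$ for the projection onto its measurements. It remains to prove that $\mathbb E|f(G+\xi)|^2\le C\|f\|_2^2$.

**Step 2: Chebyshev coordinates.** Put
$$\widehat X=\frac1{2\sqrt r}\begin{pmatrix}0&X\\X^T&0\end{pmatrix},\qquad y_j(X)=\operatorname{tr}T_j(\widehat X)\quad(j=2,4,\dots\le d).$$
Every invariant polynomial of degree at most $d$ has the form $\Phi(y)$, where $\Phi$ has weighted degree at most $d$.

Let $\mathcal G$ be the event that $\|\widehat G\|_{\rm op}\le1+d^{-2}$ and that the Gram matrix of $T_1'/1,\dots,T_d'/d$ under the spectral measure of $\widehat G$ is at least $I/2$. These polynomials are orthonormal for the semicircle law on $[-1,1]$. Their pairwise products, extended as constants outside $[-1-d^{-2},1+d^{-2}]$, are $\mathrm{poly}(d)$-Lipschitz. So (F1), (F4) and Gaussian concentration give $\Pr(\mathcal G^c)\le e^{-d^2}$.

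The quantity $\|\nabla f(G)\|_F^2$ is the integral of $(\sum_j\partial_j\Phi\,T_j')^2$ against this spectral measure. On $\mathcal G$, it is at least $2\sum_j(\partial_j\Phi)^2$. By (F1), $\mathcal G^c$ carries at most half of $\mathbb E(\partial_j\Phi)^2$. Thus
$$\|\partial_j\Phi\|_2^2\le\mathbb E\|\nabla f\|_F^2\le d\|f\|_2^2.$$
This argument applies to every invariant polynomial of degree at most $d$, so it can be iterated. Taylor's formula then gives
$$\Bigl\|\sup_{\|\delta\|_\infty\le d^{-2}}|\Phi(y(G)+\delta)|\Bigr\|_2\le\exp(d\cdot\sqrt d\cdot d^{-2})\|f\|_2\le e\|f\|_2,\tag{6}$$
where $\delta$ may be complex.

**Step 3: the coordinates barely move.** Expand $y_j(G+\xi)-y_j(G)$ into terms of degree $l\ge1$ in $\xi$. Assume that $\mathcal G$ holds.

For $l\ge2$, the term is
$$\frac1{2\pi i}\oint T_j(z)\operatorname{tr}\bigl[Q_z(\widehat\xi Q_z)^l\bigr]\,dz,\qquad Q_z=(z-\widehat G)^{-1}.$$
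Take the contour at distance $2d^{-2}$ from $[-1,1]$. On it, $|T_j|\le C$ and $\|Q_z\|_{\rm op}\le d^2$.

The matrix $\mathcal S=\sum_i\widehat A_i\otimes\widehat A_i$ has Frobenius norm at most $\sqrt k/r$. For contractions $M_1,\dots,M_l$,
$$\mathbb E_\xi\bigl|\operatorname{tr}(\widehat\xi M_1\cdots\widehat\xi M_l)\bigr|^2\le l!\sum_{i_1,\dots,i_l}\bigl|\operatorname{tr}(\widehat A_{i_1}M_1\cdots\widehat A_{i_l}M_l)\bigr|^2=l!\operatorname{tr}\prod_{e=1}^l\mathcal S(M_e\otimes\overline{M_e})\le l!\,\|\mathcal S\|_F^l.$$
By (F1), the $l$-th term therefore has $L^d(\xi)$ norm at most $Cd^2\bigl(d^3(k/r^2)^{1/4}\bigr)^l$.

For $l=1$, the term is $\langle F(G),\xi\rangle$, where $F(G)$ is $r^{-1/2}$ times the upper right block of $T_j'(\widehat G)$. Extend $T_j'$ by constants as before. Then $F$ is odd and $Cd^4/r$-Lipschitz in Frobenius norm.

Form $G'$ by resampling the coordinates of $G$ that were measured in earlier rounds. Then $G'$ is Gaussian and independent of $P$. Except with probability $Ce^{-d^2}$, Poincaré's inequality and concentration give
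$$\|G-G'\|_F\le C(\sqrt k+d),\qquad\|PF(G')\|_F\le Cd^4(\sqrt k+d)/r.$$
Given such a $G$, the linear term is a complex Gaussian with standard deviation at most $Cd^4(\sqrt k+d)/r$.

So, outside an event of probability $Cde^{-d^2}$, every difference $y_j(G+\xi)-y_j(G)$ has $L^d(\xi)$ norm at most $d^{-3}$. By Markov's inequality, all these differences are at most $d^{-2}$, except with total probability $2d^{1-d}$.

**Step 4: conclusion.** Outside this exceptional event, use (6). Applying (F1) first conditionally on the earlier rounds and then unconditionally gives $\|f(G+\xi)\|_4\le C_0^d\|f\|_2$ for an absolute $C_0$. By Cauchy–Schwarz, the exceptional event contributes at most $\|f\|_2^2$ for large $d$. $\square$

### 5.3 The hard pair

By Theorem 4, it suffices to treat sketches. Put $m=\lceil CR\log n\rceil$, and take $\psi$ from (2) with $B=(Dm)^{C_1}$. Its positive and negative parts have a common mass $\mu\le(Dm)^{O(1)}$. Normalize them to probability laws $\nu^\pm$. Set
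$$r=\lfloor n/(Dm)^{C_2}\rfloor,\qquad1-\rho^2=(Dm)^{-C_3},$$
where $C_1\ll C_2\ll C_3$.

Draw $u_1,\dots,u_{n-r+1}$ independently from $\nu^\pm$. Put $x_i=\theta\sqrt{u_i}$, where $\theta^2=(r-2)/(m^2B)$, so that $x_i^2\le r-2$. With Haar orthogonal $O_1,O_2$ and an $n\times n$ Gaussian $Z$, define
$$X^\pm=O_1\Bigl(\rho\,\bigl(G_0\oplus\mathrm{diag}(x_i)\bigr)+\sqrt{1-\rho^2}\,Z\Bigr)O_2.$$

**The gap.** Under $\nu^+$, with probability $0.99$, at least $n/(4\mu)$ of the $u_i$ equal 1. Under $\nu^-$, (2) gives $\sum_iu_i^{p/2}\le Cm^{p+1}B^{-\gamma}n/\mu$ with probability $0.99$.

The catalyst $G_0$ has norm $O(r^{1/p+1/2})$, and the noise has norm $O(\sqrt{1-\rho^2}\,n^{1/p+1/2})$. By our choices, both are $o(\theta(n/\mu)^{1/p}/D)$. So a $D$-approximation distinguishes $X^+$ from $X^-$ with constant advantage.

**Indistinguishability.** Change the law of one $u_i$ at a time. By Haar invariance, we may insert fresh rotations on the block $x_i\oplus G_0$. Condition on everything outside this block, including $O_1,O_2$ and the sketch's coins. The sketch becomes an $R$-round sketch of $\rho Y_{x_i}+\sqrt{1-\rho^2}Z$.

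If $\mathcal A$ is its acceptance indicator, it accepts with probability $\sum_d\rho^d\,\mathbb E[\mathcal Af_{d,x_i}]$. Put $J=\lceil C\log n/(1-\rho)\rceil$, and assume $k\le r^2/J^C$. We have $r\ge J^C$ whenever the claimed bound is nontrivial. Split the sum into three ranges.

- Terms with $d\le2m$ have equal averages under $\nu^+$ and $\nu^-$.
- By Lemmas 5.1 and 5.2, terms with $2m<d\le J$ total at most $n^{O(1)}2^{-m/R}$.
- By Lemma 5.1 with $t=\rho$, terms with $d>J$ total at most $n^{O(1)}\rho^{J/2}$.

Each step therefore changes the acceptance probability by at most $n^{-2}$. There are at most $n$ steps, a contradiction. Hence $k>r^2/J^C\ge n^2/(DR\log n)^{O(1)}$. $\square$

## 6. All unitarily invariant norms: proof of Theorem 3

Vectors in this section are nonnegative and non-increasing. Let $\varphi(N)$ be the $E$-norm of a vector of $N$ ones. Write $\lesssim$ for inequality up to a fixed power of $\log n$.

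### 6.1 The upper bound

Let $e_j(x)$ be the $j$-th elementary symmetric polynomial in $x_1^2,\dots,x_n^2$. Define $e_j(X)$ through the singular values. Put
$$K=\lceil2\log_2n\rceil,\qquad\delta=c/K,\qquad r'=\lceil4r/\delta\rceil,\qquad t=\lceil Cr'/\delta^2\rceil.$$
The sketch stores $O(\log n)$ independent copies of $SXT^T$, where $S,T$ are $t\times n$ Gaussian matrices.

By Cauchy–Binet, $e_j(SX)$ is a nonnegative combination of $j\times j$ Wishart determinants, with total weight $e_j(X)$. Each determinant is distributed as $\prod_{i<j}\chi^2_{t-i}$. It has mean $(t)_j=t(t-1)\cdots(t-j+1)$ and second moment at most $e^{4j/t}(t)_j^2$.

Apply Minkowski's inequality for $S$ and then for $T$. It shows that $e_j(SXT^T)/(t)_j^2$ is an unbiased estimate of $e_j(X)$, with relative variance at most $e^{8j/t}-1$. Medians therefore estimate all $e_j(X)$, $j\le r'$, within a factor $e^{\pm\delta}$.

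Output the supremum of $\|x\|_E$ over all vectors consistent with these estimates. It suffices to show that any two consistent vectors satisfy
$$\|x\|_E\le CK\Delta_E(r)\|y\|_E.\tag{7}$$

Put $F_x(z)=\sum_i\log(1+zx_i^2)$. Scale both vectors so that $\max(F_x'(1),F_y'(1))=4r$. If this is impossible, both have at most $4r$ nonzero entries. In that case, scale so that all nonzero $x_i$ are at least $K$.

For $0\le z\le1$, the distribution $j\mapsto e_j(x)z^je^{-F_x(z)}$ has mean $zF_x'(z)\le4r$, and likewise for $y$. Its mass beyond $r'$ is at most $\delta$. Hence
$$|F_x(z)-F_y(z)|\le4\delta\qquad(0\le z\le1).$$

For $q\ge1$, put $z_j=j^2/q^2$ and
$$\phi_q(u)=\int_{u/2}^u\prod_{j=1}^q\frac{z_jv}{1+z_jv}\,\frac{dv}v.$$
By partial fractions, the product equals $\sum_jw_j\frac{z_jv}{1+z_jv}$, where $w_j=\prod_{i\ne j}\frac{z_i}{z_i-z_j}$. By (1), $|w_j|\le2$. So for every $\tau\ge1$,
$$\Bigl|\sum_i\phi_q(x_i^2/\tau^2)-\sum_i\phi_q(y_i^2/\tau^2)\Bigr|\le16q\delta.\tag{8}$$
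Also $C^{-q}\min(u,1)^q\le\phi_q(u)\le\min(u,1)^q$. For $u\ge q^2$ we have $\phi_q(u)\ge c_1$, an absolute positive constant.

*Large entries.* Suppose $x_i\ge K$, and apply (8) with $q=K$ and $\tau=x_i/K$. It shows that at least $c_1i/2$ entries of $y$ exceed $x_i/(2K)$. So the entries of $x$ that are at least $K$ have norm at most $CK\|y\|_E$. This settles the case of at most $4r$ nonzero entries.

*Other entries.* Put $\bar x=\min(x,1)$ and $\bar y=\min(y,1)$. With $\tau=1$, (8) gives $\|\bar x\|_{2q}\le C\max(1,\|\bar y\|_{2q})$ for every $q$. The inequalities $F'(1)/2\le F(1)-F(1/2)\le F'(1)$ give $\|\bar y\|_2^2\ge F_y'(1)\ge r$. Hence $\|\bar x\|_E\le C\Delta_E(r)\|y\|_E$. The remaining entries of $x$ are bounded by $K\bar x$, which proves (7).

Rounding the sketch gives the streaming algorithm.

### 6.2 The lower bound

The next lemma is a variant of the spiked-matrix calculation in [LW2].

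**Lemma 6.1.** Let $P(t)$ be the acceptance probability of a one-round sketch with $k$ measurements on $G+tgh^T$, where $G,g,h$ are independent standard Gaussians. Then, for all $t$,
$$P(t)=\sum_{q\ge0}b_qt^{2q}\pm n^{-10},\qquad|b_q|\le(\sqrt k\log^2n)^q.$$

*Proof.* Fix the coins, and let the sketch $\mathcal L$ have orthonormal rows. Put $v=\mathcal L(gh^T)$. By (F1), the event $\mathcal E=\{\|v\|\le\sqrt k\log^2n\}$ fails with probability at most $n^{-10}$.

Expand the truncated likelihood ratio as $\mathbb E_v[1_{\mathcal E}e^{t\langle v,y\rangle-t^2\|v\|^2/2}]=\sum_dt^df_d(y)$. Odd terms vanish by symmetry. For an independent copy $v'$, we have $\|f_d\|_2^2=\mathbb E[1_{\mathcal E}1_{\mathcal E'}\langle v,v'\rangle^d]/d!$.

Given $v'$, we have $\langle v,v'\rangle=g^TAh$ with $\|A\|_F=\|v'\|$. For even $d$, its $d$-th moment is at most $((d-1)!!)^2\|A\|_F^d\le d!\,\|A\|_F^d$. So $\|f_{2q}\|_2\le(\sqrt k\log^2n)^q$. $\square$

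We may assume that $r$ and $\Delta=\Delta_E(r)$ exceed large powers of $\log n$. Take $x,y$ that attain $\Delta$ within a factor 2. A dyadic decomposition of $x$ gives $N$ and $s=x_N$ such that
$$s\varphi(N)\gtrsim\Delta\|y\|_E.\tag{9}$$

If $\|y\|_{2q}\ge1$, let $N_q$ maximize $iy_i^{2q}$ over $i$, and put $s_q=y_{N_q}$. Otherwise put $N_q=s_q=1$, and call $q$ *virtual*. The index 1 is not virtual. We have
$$Ns^{2q}\le H_nN_qs_q^{2q},\qquad s_q\le1,\qquad N_q\le N_1,\qquad N_1s_1^2\ge r/H_n.\tag{10}$$
For non-virtual $q$, we also have $s_q\varphi(N_q)\le\|y\|_E$.

**Case 1: $N\ge N_1$.** Let $r'$ be the largest even integer at most $N_1/(32\ell)$. Apply Corollary 3.5 with one message, using $r'$ in place of $r$ and $\lfloor N/(8r')\rfloor$ in place of $N$. By (9) and (10),
$$\frac{\|\Sigma^+\|_E}{\|\Sigma^-\|_E}\gtrsim\frac{\varphi(N)\sqrt{N_1}}{\varphi(N_1)\sqrt N}\gtrsim\frac{s\varphi(N)}{s_1\varphi(N_1)}\gtrsim\Delta.$$
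So a one-message protocol needs $r'^2\gtrsim r^2$ bits. The bounds for streams and sketches follow.

**Case 2: $N<N_1$.** Put $m=\lceil\log_2n\rceil$. If $N_m>N$, then (10) gives $s\le2s_m$, and so $s\varphi(N)\le2\|y\|_E$. This contradicts (9). Hence there is $1\le a<m$ with $N_a>N\ge N_{a+1}$, and $a$ is not virtual. Set
$$u_-=(N/N_a)^{1/a},\qquad u_+=2(N/N_{a+1})^{1/(a+1)}.$$
By (10),
$$s^2u_-\le H_ns_a^2,\qquad s^2u_+\le2H_ns_{a+1}^2.\tag{11}$$
By (9), $s_a/s\lesssim1/\Delta$, so $au_-<1$ and Lemma 2.1 applies.

Let $c_u$ be the weights of $mN\psi$. The weight at 1 is $mN$. The other weights have modulus at most $mN_a$ at lower nodes and at most $mN_{a+1}$ at upper nodes. If $a+1$ is virtual, delete the upper nodes.

In dimension $N_1\times N_1$, padded with zeros, define
$$X^\pm=\frac{s_1}{\sqrt{N_1}}G+\sum_u\frac{s\sqrt u}{N_1}\sum_{i=1}^{n_u}g_{u,i}h_{u,i}^T,\qquad n_u\sim\mathrm{Poisson}(\max(\pm c_u,0)).$$
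All variables are independent, and the vectors are standard Gaussian.

*The gap.* With high probability, each matrix $N_1^{-1}\sum_ig_{u,i}h_{u,i}^T$ has operator norm $O(m)$. Its rank is $O(mN_a)$ at a lower node and $O(mN_{a+1})$ at an upper node. By (11), the Gaussian term and all terms with $u\ne1$ have total norm $\lesssim\|y\|_E$.

The term $u=1$ occurs only in $X^+$. With high probability $n_1\ge N$, and its normalized sum has squared Frobenius norm at least $n_1/2$. Its rank is at most $n_1$, so its top $N$ singular values have average $\gtrsim1$. This term therefore has norm $\gtrsim s\varphi(N)$. By (9), the norms of $X^+$ and $X^-$ are separated by a factor $\gtrsim\Delta$.

*Indistinguishability.* Interpolate linearly between the two vectors of Poisson means. The derivative of the acceptance probability is $\sum_uc_u(P_u-P_0)$, where $P_u$ is the acceptance probability with one extra term at node $u$. Condition on the other terms and apply Lemma 6.1. The derivative has modulus at most
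$$o(1)+\sum_{q\ge1}\beta^q\Bigl|\sum_uc_u(s^2u)^q\Bigr|,\qquad\beta=\frac{\sqrt k\log^2n}{N_1s_1^2}\lesssim\frac{\sqrt k}r.$$

Every node satisfies $s^2u\le2H_nm^2$. For $q\le m$, only the deleted nodes prevent exact cancellation, and their total weight is at most $m^2$. For $q>m$, use $\sum_u|c_u|\le n^2$.

If $k\le r^2/\log^Cn$, then $2H_nm^2\beta\le m^{-3}$, and the derivative is $o(1)$. So the sketch cannot distinguish $X^+$ from $X^-$. Theorem 4 with $R=1$ transfers this bound to streams. $\square$

## References

- [AGL] S. Arunachalam, U. Girish, N. Lifshitz. One clean qubit suffices for quantum communication advantage. 2023.
- [AHLW] Y. Ai, W. Hu, Y. Li, D. Woodruff. New characterizations in turnstile streams with applications. CCC 2016.
- [AKR] A. Andoni, R. Krauthgamer, I. Razenshteyn. Sketching and embedding are equivalent for norms. arXiv:1411.2577.
- [AKSY] S. Assadi, G. Kol, R. Saxena, H. Yu. Multi-pass graph streaming lower bounds for cycle counting, MAX-CUT, matching size, and other problems. FOCS 2020.
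- [Bai] Z. D. Bai. Convergence rate of expected spectral distributions of large random matrices, Part II. Ann. Probab. 21 (1993).
- [BBCKY] J. Błasiok, V. Braverman, S. Chestnut, R. Krauthgamer, L. Yang. Streaming symmetric norms via measure concentration. arXiv:1511.01111.
- [GV] W. T. Gowers, E. Viola. Interleaved group products. arXiv:1804.09787.
- [HLY] K. Hosseini, S. Lovett, G. Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019.
- [JLY] Jiang, Liu, Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. 2026.
- [KW] P. Kacham, D. Woodruff. Lower bounds on adaptive sensing for matrix recovery. arXiv:2311.17281.
- [LNW] Y. Li, H. Nguyễn, D. Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.
- [LW1] Y. Li, D. Woodruff. On approximating functions of the singular values in a stream. arXiv:1604.08679.
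- [LW2] Y. Li, D. Woodruff. Tight bounds for sketching the operator norm, Schatten norms, and subspace embeddings. arXiv:2202.09797.
- [LW3] Y. Li, D. Woodruff. Embeddings of Schatten norms with applications to data streams. arXiv:1702.05626.
- [Me] E. Meckes. *The Random Matrix Theory of the Classical Compact Groups.* Cambridge, 2019.
- [RV] M. Rudelson, R. Vershynin. Hanson–Wright inequality and sub-gaussian concentration. Electron. Commun. Probab. 18 (2013).
- [Sh] A. Shalev. Simple groups, interleaved products, complexity and conjectures of Gowers and Viola. arXiv:1601.00795.
- [vM] P. van Moerbeke. The spectrum of Jacobi matrices. Invent. Math. 37 (1976).
- [Y] L. F. Yang. Near-optimal bounds for sketching the Schatten norms. arXiv:2608.22247.
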